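\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\rca}{\mathsf{RCA}_0}
\newcommand{\rt}{\mathsf{RT}}
\newcommand{\srt}{\mathsf{SRT}}
\newcommand{\rrt}{\mathsf{RRT}}
\newcommand{\coh}{\mathsf{COH}}
\newcommand{\emo}{\mathsf{EM}}
\newcommand{\semo}{\mathsf{SEM}}
\newcommand{\ads}{\mathsf{ADS}}
\newcommand{\sads}{\mathsf{SADS}}
\newcommand{\ts}{\mathsf{TS}}
\newcommand{\fs}{\mathsf{FS}}
\newcommand{\isig}{\mathsf{I}\Sigma^0}
\newcommand{\bsig}{\mathsf{B}\Sigma^0}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\des}{\operatorname{des}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

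\title{Coding cohesiveness into solutions to Ramsey-like problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ramsey's theorem for pairs implies the cohesiveness principle. We show that this remains true, in $\omega$-models, when homogeneity is weakened to the avoidance of any one finite pattern. For each sequence of sets $\vec R$, we define an $\vec R$-computable coloring of pairs such that every infinite set either contains all finite patterns of colors or computes, together with $\vec R$, an $\vec R$-cohesive set.

It follows that the Erd\H{o}s-Moser theorem and every other Ramsey-like theorem of exponent at least two imply cohesiveness over $\rca + \isig_2$, and that the thin set and free set theorems for pairs and the rainbow Ramsey theorem for triples imply it over $\rca + \isig_3$. We also obtain a lower bound for iterated jump control: there is a computable coloring of $(n+1)$-tuples all of whose infinite thin sets have an $n$th jump of PA degree over $\emptyset^{(n)}$.
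\end{abstract}

\maketitle

\section{Introduction}

A forcing construction which controls the jump of a solution to a Ramsey-type problem usually runs with an oracle of PA degree over $\emptyset'$. For Ramsey's theorem itself this oracle is necessary, because homogeneous sets can code cohesive sets. The coding uses homogeneity directly, and gives nothing for weaker requirements such as transitivity or thinness. We present a different coding, which applies to all these requirements at once.

\subsection{Reverse mathematics}

We compare statements of second-order arithmetic over the base theory $\rca$, possibly strengthened by the induction scheme $\isig_n$ or the bounding scheme $\bsig_n$. The $\omega$-models of $\rca$ are the Turing ideals, and they satisfy all these schemes. A problem $\mathsf{P}$ is \emph{computably reducible} to a problem $\mathsf{Q}$ if every instance $X$ of $\mathsf{P}$ computes an instance of $\mathsf{Q}$ each of whose solutions, joined with $X$, computes a solution to $X$. General references are Simpson~\cite{Simpson} and Hirschfeldt~\cite{Hirschfeldt}.

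The study of Ramsey's theorem for pairs ($\rt^2_2$) is organized around its decomposition into a stable part ($\srt^2_2$) and the cohesiveness principle ($\coh$), due to Cholak, Jockusch and Slaman~\cite{CJS} and Mileti~\cite{Mileti}. Monin and Patey~\cite{MoninPatey} built an $\omega$-model of $\srt^2_2$ in which $\coh$ fails. The Erd\H{o}s-Moser theorem ($\emo$) and the thin set and free set theorems for pairs ($\ts^2$, $\fs^2$) are also proved by combining a stable version with $\coh$. To our knowledge, it was not known for any of them whether $\coh$ can be recovered, even in $\omega$-models. See~\cite{CGHJ,Hirschfeldt,PateyOpen} for the problems surrounding these statements.

\subsection{The cost of controlling jumps}

Patey~\cite{PateyJumps} developed notions of forcing which control all the jumps of solutions to $\coh$ and $\emo$, as a step towards doing the same for the thin set, free set and rainbow Ramsey hierarchies. In that work, the first jump of a transitive subtournament is controlled by an arbitrary PA degree over $\emptyset'$. PA degrees over $\emptyset^{(n)}$ play the same role for the $n$th jump in later work on the pigeonhole principle~\cite{LPM}.

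One would like to know whether these oracles belong to the method or to the problems. At the first level, this is a question about cohesiveness: Jockusch and Stephan~\cite{JS} showed that a set computes a cohesive set for every uniformly computable sequence if and only if its jump has PA degree over $\emptyset'$.

Two earlier results point towards an answer. Patey~\cite{PateyRainbow} proved that $\emo$ implies the disjunction of $\coh$ and the stable thin set theorem for pairs. Mimouni and Patey~\cite{MimouniPatey} constructed a computable $2$-coloring of pairs such that every infinite set avoiding some finite pattern computes a function which is diagonally non-computable relative to $\emptyset'$. The latter conclusion holds of almost every set, whereas almost no set has a jump of PA degree over $\emptyset'$.

\subsection{Avoiding a pattern}

The following framework comes from~\cite{PateyModuli,MimouniPatey}.

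\begin{definition}[Patterns]
An \emph{$n$-pattern} is a map $\pi : [\{0,\dots,\ell-1\}]^n \to \omega$, where $\ell \geq n$. A coloring $g : [\omega]^n \to \omega$ \emph{realizes $\pi$ on} a set $H$ if there are $x_0 < \dots < x_{\ell-1}$ in $H$ such that
$$g(x_{a_0},\dots,x_{a_{n-1}}) = \pi(a_0,\dots,a_{n-1}) \quad\text{whenever } a_0 < \dots < a_{n-1} < \ell.$$
For $k \leq \omega$ larger than all the values of $\pi$, the \emph{Ramsey-like statement} $\rt^n_k(\pi)$ asserts that for every $g : [\omega]^n \to k$, there is an infinite set on which $g$ does not realize $\pi$.
\end{definition}

Homogeneous sets, transitive sets and thin sets each avoid some pattern. Our main result, Theorem~\ref{thm:main}, says that avoiding a pattern is already enough to code cohesiveness. The next theorem collects its principal consequences, which are Corollary~\ref{cor:ramseylike} and Theorems~\ref{thm:em}, \ref{thm:ts} and~\ref{thm:iterated}.

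\begin{theorem}\
\begin{itemize}
\item[1.] Over $\rca + \isig_2$, $\coh$ follows from $\emo$, and from each statement $\rt^n_k(\pi)$ with $n \geq 2$.
\item[2.] Over $\rca + \isig_3$, $\coh$ follows from each of $\ts^2$, $\fs^2$ and the rainbow Ramsey theorem for triples.
\item[3.] For every $n \geq 1$, there is a computable coloring of $[\omega]^{n+1}$ such that, for each infinite thin set $H$, the set $H^{(n)}$ has PA degree over $\emptyset^{(n)}$.
\end{itemize}
The implications in 1 and 2 hold in every $\omega$-model, and are witnessed by computable reductions.
\end{theorem}

Our proofs use the stated induction, and we do not establish the implications over $\rca$ alone. Proposition~\ref{prop:dichotomy} gives what we can prove about $\emo$ in that theory.

\subsection{Definitions and notation}

We identify sets with their characteristic functions, and elements of $[\omega]^n$ with increasing tuples. When we argue in second-order arithmetic, $\omega$ stands for the integers of the model. We use the Cantor pairing function, so $j, e \leq \langle j,e\rangle$, and a coding of binary strings in which the code of a string is at least its length.

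We write $\alpha \preceq \beta$ if $\alpha$ is an initial segment of $\beta$, and denote concatenation by juxtaposition. For a binary string $W$, we let $\overline W$ be the result of exchanging $0$ and $1$ in $W$. We let $W^{\geq q}$ be the result of deleting its first $q$ letters, which is empty if $|W| \leq q$. The number of \emph{descents} of $W$ is
$$\des(W) = |\{ j : j+1 < |W|,\ W(j) = 1,\ W(j+1) = 0\}|.$$
If $W$ is non-empty with last letter $\varepsilon$, then for every string $T$,
\begin{equation}\label{eq:des}
\des(WT) = \des(W) + \des(\varepsilon T).
\end{equation}

A set has \emph{PA degree over $X$} if it computes a total $\{0,1\}$-valued function $d$ such that $d(e) = \Phi^X_e(e)$ whenever $\Phi^X_e(e)$ halts with a value in $\{0,1\}$.

\section{Avoiding a pattern yields a cohesive set}\label{sec:main}

\begin{definition}[Cohesiveness]
Let $\vec R = R_0, R_1, \dots$ be a sequence of sets. A set $C$ is \emph{$\vec R$-cohesive} if it is infinite and, for each $e$, one of $C \cap R_e$ and $C \smallsetminus R_e$ is finite. $\coh$ asserts that every sequence has a cohesive set.
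\end{definition}

\begin{theorem}\label{thm:main}
For every sequence of sets $\vec R$, there is an $\vec R$-computable coloring $f : [\omega]^2 \to \omega$ with the following property. If $H$ is infinite and $\pi$ is a $2$-pattern, then either $f$ realizes $\pi$ on $H$, or $\vec R \oplus H$ computes an $\vec R$-cohesive set.

This is provable in $\rca + \isig_3$. For each fixed $\pi$, it is provable in $\rca + \isig_2$.
\end{theorem}

We first derive the consequence for Ramsey-like statements.

\begin{corollary}\label{cor:ramseylike}
Let $\pi$ be an $n$-pattern with $n \geq 2$. Then $\coh$ is computably reducible to $\rt^n_k(\pi)$, and $\rca + \isig_2 \vdash \rt^n_k(\pi) \to \coh$.
\end{corollary}

\begin{proof}
Let $\rho$ be an injective $2$-pattern on the same set $\{0,\dots,\ell-1\}$ as $\pi$. Given $\vec R$, let $f$ be as in Theorem~\ref{thm:main}. Since $n \geq 2$, for each $x_0 < \dots < x_{n-1}$ there is at most one tuple $a_0 < \dots < a_{n-1} < \ell$ with $f(x_s,x_t) = \rho(a_s,a_t)$ for all $s<t<n$. Put $g(\vec x) = \pi(\vec a)$ if this tuple exists, and $g(\vec x) = 0$ otherwise. If $f$ realizes $\rho$ on $H$, then $g$ realizes $\pi$ on $H$. So for every solution $H$ to $g$, the set $\vec R \oplus H$ computes an $\vec R$-cohesive set.
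\end{proof}

Here is the idea of the proof of Theorem~\ref{thm:main}. We attach to each integer $x$ a binary sequence $b_x$, whose positions are divided into infinitely many levels. Most levels are eventually independent of $x$. The others, which are very sparse, each carry a copy of $\vec R$. An oracle which computes no cohesive set is then subject to two opposite constraints. It cannot make the $b_x$ converge on high levels, since it would then compute a cohesive set. It also cannot keep two sequences of integers apart on all high levels, since it would then locate the sparse levels.

Comparing $b_x$ and $b_y$ level by level produces a binary word. The two constraints allow us to build such words by concatenating pieces chosen independently. The number of descents is sensitive to the junction between two pieces, and this lets us give it any residue modulo any power of two.

Counting oscillations in order to obtain a coloring which takes every value on every large set is an idea of Todor\v{c}evi\'c~\cite{Todorcevic}, from uncountable combinatorics. The set of sparse levels is in the spirit of Dekker's deficiency sets~\cite{Dekker}.

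We argue in $\rca + \isig_2$. This theory proves $\bsig_2$, the infinite pigeonhole principle, the limit lemma, and the least number principle for $\Pi^0_2$ formulas. Three inductions go beyond it, all in Section~\ref{sec:realizing}, and we point them out when they occur.

\subsection{The coloring}

Fix $\vec R$. For a binary string $\sigma$, let
$$R_\sigma = \{x : (\forall e < |\sigma|)\ R_e(x) = \sigma(e)\}.$$
Let $\lambda_n$ be the lexicographically least string $\sigma$ of length $n$ such that $R_\sigma$ is infinite. Let $t_n$ be the least $t$ such that $R_\tau \subseteq [0,t)$ for every string $\tau$ of length $n$ which precedes $\lambda_n$. Then $\lambda_n \preceq \lambda_{n+1}$ and $t_n \leq t_{n+1}$. Put
$$L = \{ \langle \lambda_n, t_n\rangle : n \in \omega\}.$$
The set $L$ is unbounded. It is $\Pi^0_2(\vec R)$, since $\langle \sigma,t\rangle \in L$ if and only if $R_\sigma$ is infinite and $t$ is least such that $[0,t)$ contains all the $R_\tau$ with $|\tau| = |\sigma|$ and $\tau$ preceding $\sigma$.

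Write $L = \{ j : \forall a\, \exists c\ \theta(j,a,c)\}$ with $\theta$ computable in $\vec R$. Let $N_j(x)$ be the largest $n \leq x$ such that $(\forall a<n)(\exists c<x)\,\theta(j,a,c)$. The function $N_j$ is non-decreasing. It is unbounded if $j \in L$, and eventually constant otherwise. Define $b_x \in 2^\omega$ by
$$b_x(\langle j,e\rangle) = R_e(N_j(x)).$$
We say that the position $\langle j,e\rangle$ has \emph{level} $j$. Two strings of equal length \emph{agree from level $q$} if they agree at all positions of level at least $q$.

\begin{definition}[Comparison word]
Let $\alpha,\beta$ be binary strings of equal length. The \emph{comparison word} $W(\alpha,\beta)$ has as its length the least $q$ such that $\alpha$ and $\beta$ agree from level $q$. For $j<q$, its $j$th letter is $\alpha(i)$, where $i$ is the first position of level at least $j$ at which $\alpha$ and $\beta$ differ.
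\end{definition}

Thus the $j$th letter is $1$ when $\alpha$ is lexicographically greater than $\beta$ on the positions of level at least $j$, and $0$ when it is smaller.

\begin{lemma}\label{lem:words}
Let $|\alpha| = |\beta|$ and $|\alpha'| = |\beta'|$.
\begin{itemize}
\item[a)] $W(\beta,\alpha) = \overline{W(\alpha,\beta)}$.
\item[b)] If $\alpha \preceq \alpha'$ and $\beta \preceq \beta'$, then $W(\alpha,\beta) \preceq W(\alpha',\beta')$.
\item[c)] If $\alpha, \alpha'$ agree from level $q$, and so do $\beta,\beta'$, then $W(\alpha,\beta)^{\geq q} = W(\alpha',\beta')^{\geq q}$.
\end{itemize}
\end{lemma}

\begin{proof}
Clause a) is immediate. For b), a first difference of level at least $j$ remains the first one when the strings are extended. For c), the existence and the value of the $j$th letter depend only on the positions of level at least $j$.
\end{proof}

\begin{definition}[The coloring]
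For $x<y$, let
$$\osc(x,y) = \des\big(W(b_x \uh x,\ b_y \uh x)\big),$$
and let $f(x,y)$ be the largest $c$ such that $2^c$ divides $\osc(x,y)+1$.
\end{definition}

The coloring $f$ is $\vec R$-computable. For the rest of Section~\ref{sec:main}, fix a set $Z \geq_T \vec R$ which \emph{computes no $\vec R$-cohesive set}. We will show that $f$ realizes every pattern on every infinite $Z$-computable set. We begin by observing that $Z'$ cannot bound the gaps of $L$.

\begin{lemma}\label{lem:sparse}
Let $G(q,k)$ be a $\Pi^0_1(Z)$ relation which implies $L \cap [q,k) \neq \emptyset$. Then there is some $q$ such that $G(q,k)$ fails for every $k$.
\end{lemma}

\begin{proof}
Suppose not. Let $k_0 = 0$, and let $k_{i+1}$ be the least $k$ such that $G(k_i,k)$ holds. By $\isig_2$, this defines a total $Z'$-computable sequence. The interval $[0,k_{n+1})$ contains at least $n+1$ members of $L$, so it contains $\langle\lambda_m,t_m\rangle$ for some $m \geq n$. Hence $t_n \leq t_m < k_{n+1}$. Therefore $\lambda_n$ is the least string $\sigma$ of length $n$ such that $R_\sigma \not\subseteq [0,k_{n+1})$, and $p = \bigcup_n \lambda_n$ is $Z'$-computable.

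We finish as in~\cite{JS}. Let $(p_s)$ be a $Z$-computable approximation to $p$. Having chosen $x_0 < \dots < x_{n-1}$, search for some $s \geq n$ and some $x_n \in R_{p_s \uh n}$ above the previous choices. The search halts, because $p_s \uh n = \lambda_n$ for all large $s$. For each $e$, we have $R_e(x_n) = p(e)$ for all large $n$. So $\{x_0,x_1,\dots\}$ is a $Z$-computable $\vec R$-cohesive set, a contradiction.
\end{proof}

\subsection{Threads and fans}

\begin{definition}[Threads]
A \emph{thread} is a $Z$-computable function $u : \omega \to \omega$ such that $u(n) \geq n$ for all $n$. If $u$ and $h$ are threads, so is $u \circ h$. We call it a \emph{subthread} of $u$, obtained by \emph{reindexing} along $h$.

A string $\alpha$ is a \emph{stem} of $u$ if $\alpha \preceq b_{u(n)}$ for all $n$. We write $u \sim_q v$ if, for all $n$, the strings $b_{u(n)} \uh n$ and $b_{v(n)} \uh n$ agree from level $q$.
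\end{definition}

The following facts will be used freely.
\begin{itemize}
\item Each $\sim_q$ is an equivalence relation, and it implies $\sim_{q'}$ for $q' \geq q$. If $u \sim_q v$, then $u \circ h \sim_q v \circ h$ for every thread $h$.
\item A stem of $u$ is a stem of each subthread of $u$, and two stems of the same thread are comparable.
\item If $u \sim_q v$, then stems of $u$ and $v$ of equal length agree from level $q$.
\item Given finitely many threads and an integer $k$, there is a \emph{common reindexing}, that is, one along a single $h$, after which they all have stems of length $k$. Indeed, by the pigeonhole principle, the tuple of the strings $b_{u(n)} \uh k$ takes some value for infinitely many $n$, and we let $h$ enumerate these $n$.
\end{itemize}

\begin{definition}[Fans]
A \emph{fan} of \emph{height} $q \geq 1$ is a tuple of threads $(u; v_0,\dots,v_{m-1})$ with $m \geq 1$, together with stems $\alpha;\beta_0,\dots,\beta_{m-1}$ of a common length, such that
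\begin{itemize}
\item[(i)] $u \sim_q v_i$ for each $i<m$;
\item[(ii)] the words $W_i = W(\alpha,\beta_i)$ all have length $q$, and all have the same last letter.
\end{itemize}
We call $u$ the \emph{center}, the $v_i$ the \emph{rays}, and the $W_i$ the \emph{words} of the fan. Its \emph{spectrum} is the set $\{\des(W_i) : i<m\}$.
\end{definition}

If we apply a common reindexing to a fan and pass to longer stems of a common length, we get a fan with the same height and the same words. Indeed, the new words extend the old ones by Lemma~\ref{lem:words}b), and they have length at most $q$ by (i).

The next lemma expresses the two constraints described above. It is the only place where we use the assumption on $Z$.

\begin{lemma}\label{lem:merge}
For all threads $u,v$ and every $r$, there are subthreads $u'$ of $u$ and $v'$ of $v$ such that $(u';v')$ is a fan of height greater than $r$.
\end{lemma}

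\begin{proof}
\emph{Separation.} Choose $j \in L$ with $j \geq r$. The set $\{N_j(u(n)) : n \in \omega\}$ is infinite and $Z$-c.e., so it has an infinite $Z$-computable subset. This subset is not $\vec R$-cohesive. Hence there is a position $i = \langle j,e\rangle$ such that $b_{u(n)}(i)$ takes both values infinitely often. Replace $v$ by a subthread with a stem of length $i+1$. Then replace $u$ by a subthread with a stem of length $i+1$ which has the opposite value at $i$.

\emph{Merging.} Let $G(q,k)$ be the $\Pi^0_1(Z)$ statement
\begin{quote}
for every $n \geq k$, the strings $b_{u(n)} \uh k$ and $b_{v(n)} \uh k$ do not agree from level $q$.
\end{quote}
Suppose that $L \cap [q,k) = \emptyset$. By $\bsig_2$, the functions $N_j$ with $q \leq j<k$ are all constant beyond some common point. Positions below $k$ have level below $k$, so $b_{u(n)} \uh k$ and $b_{v(n)} \uh k$ agree from level $q$ for all large $n$. Thus $G(q,k)$ implies $L \cap [q,k) \neq \emptyset$.

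By Lemma~\ref{lem:sparse}, there is some $q$ such that $G(q,k)$ fails for every $k$. This property of $q$ is $\Pi^0_2(Z)$, so we may take $q$ least. Let $h(k)$ be the least $n \geq k$ witnessing the failure of $G(q,k)$. Then $h$ is a thread and $u \circ h \sim_q v \circ h$. The stems chosen in the first step differ at a position of level at least $r$, so $q>r$.

By minimality of $q$, the statement $G(q-1,k)$ holds for some $k$. Apply a common reindexing to $u \circ h$ and $v \circ h$, to obtain $u' \sim_q v'$ with stems of length $k$. These stems agree from level $q$, and by $G(q-1,k)$ they do not agree from level $q-1$. Their comparison word therefore has length exactly $q$.
\end{proof}

We also need fans with two rays whose words differ at a prescribed place.

\begin{lemma}\label{lem:tworays}
For every thread $w$ and every $q$, there is a fan of height greater than $q$, made of subthreads of $w$, which has two rays and whose words $V_0,V_1$ satisfy $V_0(q) = 0$ and $V_1(q) = 1$.
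\end{lemma}

\begin{proof}
By Lemma~\ref{lem:merge}, $w$ has two subthreads with stems which do not agree from level $q$. Apply the lemma again, with the second of these as both $u$ and $v$. After lengthening the stems, we have three subthreads of $w$ with stems of a common length, no two of which agree from level $q$. Order these stems lexicographically on the positions of level at least $q$. Call the threads $w_1, w_*, w_0$ in increasing order, and their stems $\gamma_1,\gamma_*,\gamma_0$. Then the $q$th letter of $W(\gamma_*,\gamma_c)$ is $c$.

By Lemma~\ref{lem:merge}, we may replace $w_0$ and $w_1$ by subthreads so that $w_0 \sim_r w_1$ for some $r>q$. By the same lemma, there are $g,h$ such that $(w_* \circ g;\ w_0 \circ h)$ is a fan of some height $q'>r$. Consider
$$(w_* \circ g;\ w_0 \circ h,\ w_1 \circ h).$$
Apply a common reindexing so that the three threads have stems of a common length, exceeding all the lengths used so far. Let $V_0,V_1$ be the comparison words of the center with the two rays. Then $|V_0| = q'$. The rays are $\sim_r$-equivalent, so all three threads are $\sim_{q'}$-equivalent, and $V_0^{\geq r} = V_1^{\geq r}$ by Lemma~\ref{lem:words}c). Since $q'>r$, the words $V_0$ and $V_1$ have the same length and the same last letter. Finally, $V_c(q) = c$ by Lemma~\ref{lem:words}b).
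\end{proof}

\subsection{Grafting fans}

All the threads of a fan look alike from its height onwards. A fan built from one of them can therefore be copied onto the others, and this concatenates the words.

\begin{lemma}[Grafting]\label{lem:graft}
Let $F = (u;v_0,\dots,v_{m-1})$ be a fan of height $q$ with words $W_i$, and let $w \sim_q u$. Let $G$ be a fan of height $q'>q$, made of subthreads of $w$, with words $V_0,\dots,V_{\ell-1}$. Then there is a fan of height $q'$ with words
$$W_i\, V_c^{\geq q} \qquad (i<m,\ c<\ell),$$
whose center is a subthread of $u$, and each of whose rays is a subthread of some $v_i$.
\end{lemma}

\begin{proof}
Write $G = (w \circ g;\ w \circ h_0,\dots,w \circ h_{\ell-1})$. We take $u \circ g$ as the center and the threads $v_i \circ h_c$ as the rays. We have
\begin{equation}\label{eq:graft}
u \circ g \sim_q w \circ g \qquad\text{and}\qquad v_i \circ h_c \sim_q w \circ h_c.
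\end{equation}
Since $w \circ g \sim_{q'} w \circ h_c$, it follows that $u \circ g \sim_{q'} v_i \circ h_c$.

Apply a common reindexing to all the threads in~\eqref{eq:graft}, so that they have stems of a common length, at least that of the stems of $F$ and of $G$. This preserves~\eqref{eq:graft} and the words of $G$. Let $X$ be the comparison word of the center with the ray $v_i \circ h_c$. The stems of $u$ and $v_i$ in $F$ are still stems of these threads, so $W_i \preceq X$ by Lemma~\ref{lem:words}b). By~\eqref{eq:graft} and Lemma~\ref{lem:words}c), we have $X^{\geq q} = V_c^{\geq q}$. As $|W_i| = q$, we get $X = W_i V_c^{\geq q}$. This word has length $q'$, and its last letter is the common last letter of the $V_c$.
\end{proof}

A fan is \emph{over $(A,B)$} if its center takes its values in $A$ and its rays take their values in $B$. The following lemma is the combinatorial core of the argument.

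\begin{lemma}\label{lem:odd}
Let $F$ be a fan over $(A,B)$ with spectrum $S$. There is a fan over $(A,B)$ with spectrum $(S+a_0) \cup (S+a_1)$, for some integers $a_0,a_1$ such that $a_0-a_1$ is odd.
\end{lemma}

\begin{proof}
Let $F$ have center $u$, height $q$ and words $W_i$, with common last letter $\varepsilon$. By Lemma~\ref{lem:merge}, there are subthreads $w,\tilde w$ of $u$ such that $(w;\tilde w)$ is a fan of some height $q_1>q$. Let $U$ be its word. By Lemma~\ref{lem:words}a), $(\tilde w;w)$ is a fan of the same height, with word $\overline U$.

Apply Lemma~\ref{lem:tworays} to $w$ and $q_1$, to get a fan $G$ with words $V_0,V_1$. Put $T_c = V_c^{\geq q_1}$, so that $T_c$ begins with the letter $c$. Since $w \sim_{q_1} \tilde w$, Lemma~\ref{lem:graft} lets us graft $G$ onto either of $(w;\tilde w)$ and $(\tilde w;w)$. We obtain two fans made of subthreads of $u$. The first has words $UT_0, UT_1$, and the second has words $\overline UT_0, \overline UT_1$.

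Grafting either of these onto $F$ gives a fan over $(A,B)$ with words $W_i\,P\,T_c$, where $P = U^{\geq q}$ in the first case and $P = \overline U^{\geq q}$ in the second. The string $P$ is non-empty, and its last letter $\delta$ is different in the two cases. By~\eqref{eq:des},
$$\des(W_i P T_c) = \des(W_i) + a_c, \qquad\text{where } a_c = \des(\varepsilon P) + \des(\delta T_c).$$
There is a descent between $\delta$ and the first letter of $T_c$ exactly when $\delta = 1$ and $c = 0$. Hence
$$a_0 - a_1 = \des(T_0) - \des(T_1) + \delta,$$
which is odd in one of the two cases.
\end{proof}

\subsection{Realizing patterns}\label{sec:realizing}

\begin{lemma}\label{lem:allcolors}
Let $A,B$ be infinite $Z$-computable sets, and let $m \geq 1$. There is an infinite $Z$-computable set $A' \subseteq A$ such that, for every $x \in A'$ and every $c<m$, there are infinitely many $y \in B$ with $f(x,y) = c$.
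\end{lemma}

\begin{proof}
We claim that for $1 \leq i \leq 2^m$, there is a fan over $(A,B)$ whose spectrum meets at least $i$ residue classes modulo $2^m$. For $i=1$, apply Lemma~\ref{lem:merge} to the increasing enumerations of $A$ and $B$. An odd number generates $\mathbb Z/2^m\mathbb Z$, so no non-empty proper subset of this group is invariant under an odd translation. Lemma~\ref{lem:odd} therefore increases the number of classes met, unless all of them are met already. The claim follows by induction on $i$. A fan is given by finite data and an index relative to $Z$, subject to a $\Pi^0_2(Z)$ condition, so this is a $\Sigma^0_3$ induction, of length $2^m$.

Fix a fan $(u;v_0,v_1,\dots)$ over $(A,B)$ whose spectrum meets every class. Let $q$ be its height, $\alpha;\beta_0,\beta_1,\dots$ its stems, and $W_i$ its words, with last letter $\varepsilon$. Put
$$A' = \{ x \in A : x \geq |\alpha| \text{ and } \alpha \preceq b_x\}.$$
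This set is infinite, since it contains $u(n)$ for every $n \geq |\alpha|$.

Let $x \in A'$ and $n>x$, and put $y_i = v_i(n)$. Then $y_i \in B$ and $y_i \geq n > x$. The word $W(b_x \uh x, b_{y_i} \uh x)$ extends $W_i$ by Lemma~\ref{lem:words}b). The rays are $\sim_q$-equivalent and $n>x$, so the strings $b_{y_i} \uh x$ all agree from level $q$. By Lemma~\ref{lem:words}c), there is a string $T$, independent of $i$, such that
$$W(b_x \uh x,\ b_{y_i} \uh x) = W_i\,T.$$
By~\eqref{eq:des}, $\osc(x,y_i) = \des(W_i) + \des(\varepsilon T)$, and these numbers meet every class modulo $2^m$. Given $c<m$, choose $i$ with $\osc(x,y_i)+1 \equiv 2^c \pmod{2^m}$. Then $f(x,y_i) = c$. Since $n$ was arbitrary, there are infinitely many such elements of $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be the coloring defined above, and let $H$ be infinite. Suppose that $Z = \vec R \oplus H$ computes no $\vec R$-cohesive set. Let $\pi$ be a $2$-pattern on $\{0,\dots,\ell-1\}$ with values below $m$.

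We show by induction on $i \leq \ell$ that there are $x_0 < \dots < x_{i-1}$ in $H$ such that $f(x_a,x_{a'}) = \pi(a,a')$ for all $a<a'<i$, and such that each of the sets
$$H_j = \{ y \in H : (\forall a<i)\ [\,y>x_a \text{ and } f(x_a,y) = \pi(a,j)\,]\} \qquad (i \leq j<\ell)$$
is infinite. For $i=0$, these sets are all equal to $H$.

Suppose the statement holds for some $i<\ell$. Starting from $A = H_i$, apply Lemma~\ref{lem:allcolors} successively with $B = H_{i+1},\dots,H_{\ell-1}$, each time replacing $A$ by $A'$. Let $x_i$ be any element of the resulting subset of $H_i$. For each $j$ with $i<j<\ell$, infinitely many $y \in H_j$ satisfy $f(x_i,y) = \pi(i,j)$. This gives the statement for $i+1$. For $i = \ell$, it says that $f$ realizes $\pi$ on $H$.

The induction on $i$ is on a $\Sigma^0_3$ formula. So is the induction on the successive applications of Lemma~\ref{lem:allcolors}, since the conclusion of that lemma is a $\Pi^0_2(Z)$ property of an index for $A'$. Hence $\isig_3$ suffices. If $\pi$ is fixed, then these two inductions and the one in Lemma~\ref{lem:allcolors} have standard length, and can be unfolded into a proof in $\rca + \isig_2$.
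\end{proof}

\section{The Erd\H{o}s-Moser theorem implies cohesiveness}

\begin{definition}[Erd\H{o}s-Moser theorem]
A \emph{tournament} on $\omega$ assigns to each pair $x \neq y$ exactly one of the arrows $x \to y$ and $y \to x$. It is \emph{stable} if, for each $x$, the direction of the arrow between $x$ and $y$ is the same for all large $y$. $\emo$ asserts that every tournament on $\omega$ is transitive on some infinite set, and $\semo$ is its restriction to stable tournaments.
\end{definition}

Bovykin and Weiermann~\cite{BW} showed that $\rt^2_2$ is equivalent to $\emo + \ads$, where $\ads$ is the ascending descending sequence principle. Likewise, $\srt^2_2$ is equivalent to $\semo + \sads$, where $\sads$ is the stable version of $\ads$. Lerman, Solomon and Towsner~\cite{LST} proved that $\emo$ does not imply $\srt^2_2$. The usual way to extract a cohesive set from $\rt^2_2$ goes through a lexicographic order. Such an order is already transitive, so that argument says nothing about $\emo$.

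\begin{theorem}\label{thm:em}
$\coh$ is computably reducible to $\emo$, and $\rca + \isig_2 \vdash \emo \to \coh$.
\end{theorem}

\begin{proof}
Given $\vec R$, let $f$ be as in Theorem~\ref{thm:main}. For $x<y$, put $x \to y$ if $f(x,y) = 0$, and $y \to x$ otherwise. Let $\pi(0,1) = \pi(1,2) = 0$ and $\pi(0,2) = 1$. A realization of $\pi$ is a cycle of length three. So if $H$ is infinite and transitive, then $\vec R \oplus H$ computes an $\vec R$-cohesive set.
\end{proof}

\begin{corollary}
Over $\rca + \isig_2$, $\emo$ is equivalent to $\semo + \coh$, and $\rt^2_2$ is equivalent to $\emo + \sads$. Moreover, there is an $\omega$-model of $\srt^2_2$ in which $\emo$ fails, as does every statement $\rt^n_k(\pi)$ with $n \geq 2$.
\end{corollary}

\begin{proof}
A tournament is stable on any set which is cohesive for the sets $\{y : x \to y\}$. Together with Theorem~\ref{thm:em}, this gives the first equivalence. Hence $\emo + \sads$ is equivalent to $\semo + \sads + \coh$, that is, to $\srt^2_2 + \coh$, and so to $\rt^2_2$. For the last assertion, apply Theorem~\ref{thm:em} and Corollary~\ref{cor:ramseylike} to the model of Monin and Patey~\cite{MoninPatey}.
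\end{proof}

We used $\isig_2$ in an essential way in Lemmas~\ref{lem:sparse} and~\ref{lem:merge}. Without it, a short separate argument strengthens the dichotomy of~\cite{PateyRainbow}. It shows that a model of $\rca + \emo$ in which $\coh$ fails would have to satisfy $\srt^2_2$, in addition to $\neg\isig_2$.

\begin{proposition}\label{prop:dichotomy}
$\rca \vdash \emo \to (\coh \vee \srt^2_2)$.
\end{proposition}

\begin{proof}
Assume $\emo$, which implies $\bsig_2$ by Kreuzer~\cite{Kreuzer}. Suppose that $\vec R$ has no cohesive set, and let $g : [\omega]^2 \to 2$ be stable, that is, $\lim_y g(x,y)$ exists for every $x$. For $x<y$, let $d(x,y)$ be $1$ if $(R_e(x))_{e<x}$ lexicographically precedes $(R_e(y))_{e<x}$, and $0$ otherwise. Put $x \to y$ if $d(x,y) \neq g(x,y)$, and $y \to x$ otherwise. Let $H$ be an infinite transitive set.

No infinite subset of $H$ is cohesive. So there are three strings $\alpha,\beta,\gamma$ of equal length, in increasing lexicographic order, such that $H$ meets each of $R_\alpha,R_\beta,R_\gamma$ in an infinite set. Let $x \in H \cap R_\beta$ with $x \geq |\beta|$, and let $y \in H \cap R_\alpha$ and $z \in H \cap R_\gamma$ be large. Then $d(x,y) = 0$ and $d(x,z) = 1$. If $\lim_s g(x,s) = 0$, then $y \to x \to z$, so $y \to z$. If the limit is $1$, then $z \to x \to y$, so $z \to y$. It follows that all such $x$ have the same limit. Using $\bsig_2$, we can thin them out to an infinite $g$-homogeneous set.
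\end{proof}

\section{Thin sets have iterated jumps of PA degree}

\begin{definition}[Thin sets, free sets and rainbows]
Let $g : [\omega]^n \to \omega$. A set $H$ is \emph{thin} for $g$ if $g$ omits some color on $[H]^n$. It is \emph{free} if $g(\vec x) \notin H \smallsetminus \vec x$ for all $\vec x \in [H]^n$, and it is a \emph{rainbow} if $g$ is injective on $[H]^n$. $\ts^n$ and $\fs^n$ assert that every such $g$ has an infinite thin set and an infinite free set, respectively. $\rrt^n_2$ asserts that $g$ has an infinite rainbow whenever it uses each color at most twice.
\end{definition}

These statements were studied by Cholak, Giusto, Hirst and Jockusch~\cite{CGHJ} and by Csima and Mileti~\cite{CM}. Wang~\cite{Wang} showed that they admit cone avoidance at every exponent. We will use two known reductions.

First, $\ts^n$ reduces to $\fs^n$~\cite{CGHJ}: if $H$ is free, then the color $\min H$ is omitted on $H \smallsetminus \{\min H\}$.

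Second, $\ts^n$ reduces to $\rrt^{n+1}_2$~\cite{PateyRainbow}. Given $g$, let the tuples $(a',\vec y)$ and $(a,\vec y)$ share a color when $a'<a<\min \vec y$ and $g(\vec y) = \langle a',a\rangle$, and keep all other colors distinct. If $a'<a$ are the first two elements of a rainbow, then $g$ omits $\langle a',a\rangle$ on the remaining elements.

\begin{theorem}\label{thm:ts}
$\coh$ is computably reducible to each of $\ts^2$, $\fs^2$ and $\rrt^3_2$, and it follows from each of them over $\rca + \isig_3$.
\end{theorem}

\begin{proof}
Given $\vec R$, let $f$ be as in Theorem~\ref{thm:main}. If $f$ omits the color $c$ on an infinite set $H$, then it does not realize the pattern which consists of one pair of color $c$. So $\vec R \oplus H$ computes an $\vec R$-cohesive set. The other two cases follow from the reductions above.
\end{proof}

The exponent $3$ is optimal for the rainbow Ramsey theorem. Indeed, almost every set $X$ bounds an $\omega$-model of $\rrt^2_2$~\cite{CM}. For almost every $X$, the set $X' \equiv_T X \oplus \emptyset'$ does not have PA degree over $\emptyset'$, by the relativization of a theorem of Jockusch and Soare~\cite{JSoare}. By~\cite{JS}, such a model does not satisfy $\coh$.

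We now return to the control of iterated jumps.

\begin{theorem}\label{thm:iterated}
For every $n \geq 1$, there is a computable coloring $g : [\omega]^{n+1} \to \omega$ such that $H^{(n)}$ has PA degree over $\emptyset^{(n)}$ for every infinite thin set $H$. The same conclusion holds for the solutions to some computable instance of $\fs^{n+1}$, and of $\rrt^{n+2}_2$.
\end{theorem}

\begin{proof}
Let $X = \emptyset^{(n-1)}$, and let $(X'_s)$ be the standard $X$-computable enumeration of $X'$. Let $R_e$ be the set of all $s$ such that $\Phi_e^{X'_s}(e)$ halts within $s$ steps with value $1$. If $\Phi_e^{X'}(e)$ halts with value $i<2$, then $R_e(s) = i$ for all large $s$. Hence, whenever $C$ is $\vec R$-cohesive, the function $e \mapsto \lim_{s \in C} R_e(s)$ witnesses that $(C \oplus X)'$ has PA degree over $X'$.

Let $f \leq_T X$ be given by Theorem~\ref{thm:main} for this sequence. By the limit lemma applied $n-1$ times, there is a computable $g$ such that
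$$f(x,y) = \lim_{s_1} \cdots \lim_{s_{n-1}} g(x,y,s_1,\dots,s_{n-1}).$$
Let $H$ be infinite. Every value of $f$ on $[H]^2$ is a value of $g$ on $[H]^{n+1}$, as one sees by choosing $s_1,\dots,s_{n-1}$ in $H$ successively large enough. So if $H$ is thin for $g$, it is thin for $f$, and $H \oplus X$ computes an $\vec R$-cohesive set. Therefore $(H \oplus X)'$ has PA degree over $\emptyset^{(n)}$, and it is computable from $H^{(n)}$. The last assertion follows from the two reductions above.
\end{proof}

For pairs, this lower bound meets the known upper bound. As far as the first jump is concerned, transitive sets and thin sets are exactly as hard to find as homogeneous sets.

\begin{corollary}
For every set $P$, the following are equivalent.
\begin{itemize}
\item[1.] $P$ has PA degree over $\emptyset'$.
\item[2.] Every computable tournament has an infinite transitive set $H$ with $H' \leq_T P$.
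\item[3.] Every computable $g : [\omega]^2 \to \omega$ has an infinite thin set $H$ with $H' \leq_T P$.
\end{itemize}
\end{corollary}

\begin{proof}
Cholak, Jockusch and Slaman~\cite{CJS} proved that if $P$ has PA degree over $\emptyset'$, then every computable $2$-coloring of pairs has an infinite homogeneous set $H$ with $H' \leq_T P$. To get 2, color a pair by the direction of its arrow. To get 3, color it according to whether $g$ takes the value $0$.

Conversely, 3 implies 1 by Theorem~\ref{thm:iterated} with $n=1$. To see that 2 implies 1, apply Theorem~\ref{thm:em} to the computable sequence $\vec R$ used in the proof of Theorem~\ref{thm:iterated} for $n=1$.
\end{proof}

\end{document}
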